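# Every fake projective plane is embedded by its bicanonical system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borisov and Keum realized one conjugate pair of fake projective planes as bicanonical surfaces in $\mathbb P^9$. They recorded as open the question whether the bicanonical map of an arbitrary fake projective plane is an embedding. We prove that it is, for all 100 fake projective planes. More strongly, no fake projective plane contains a curve of self-intersection one.

## 1. Introduction

A *fake projective plane* is a smooth projective complex surface $X\not\cong\mathbb P^2$ with the Betti numbers of $\mathbb P^2$. It is a quotient $\Pi\backslash\mathbb B$ of the complex 2-ball. Its Picard group modulo torsion is generated by an ample class $H$ with $H^2=1$ and $K_X\equiv3H$. By Prasad–Yeung [PY] and Cartwright–Steger [CS] there are exactly 50 complex conjugate pairs.

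The main theorem of Borisov and Keum [BK] gives 84 cubics that cut out one of these pairs, embedded in $\mathbb P^9$ by $|2K_X|$. The best previous results on the general embedding problem are the following.

- The bicanonical map is always an embedding outside a finite set (Di Brino–Di Cerbo [DD], Catanese–Keum [CK]).
- It is an embedding for the three pairs with 21 automorphisms, by vanishing theorems of Keum [Ke] and Galkin–Katzarkov–Mellit–Shinder [GKMS]; see [DD]. It is an embedding for seven further pairs by [CK].
- Explicit equations have been computed for 15 pairs by Borisov and his collaborators, most recently by Borisov–Mann [BM] in October 2026.

Together these give the embedding for at most half of the 50 pairs. Yeung [Y] claimed it for all but four pairs. Catanese and Keum [CK, §6] report errors in that proof, and we do not use it.

**Theorem A.** *No fake projective plane contains an effective divisor $E$ with $E^2=1$.*

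This was suggested as a conjecture in [DD, Remark 3.9].

**Theorem B.** *Let $X$ be any fake projective plane and $\tau\in\operatorname{Pic}X$ any torsion class. Then $2K_X+\tau$ is very ample. In particular, $|2K_X|$ embeds $X$ in $\mathbb P^9$ as a surface of degree 36.*

*Proof that A implies B.* Apply Reider's theorem [Re], as stated in [CK, Theorem 2.1], to the ample class $K_X+\tau$, whose square is 9. If $2K_X+\tau$ is not very ample, there is a nonzero effective divisor $E$ with $E^2\le0$ or with $K_X\equiv3E$. The first is impossible because the Picard number is one. The second is impossible by Theorem A. Riemann–Roch and Kodaira vanishing give $h^0(2K_X+\tau)=10$. ∎

We do not produce equations for the remaining planes; see §6.

**Method.** A curve with $E^2=1$ is the divisor of an automorphic form of weight one with a character. In §3 we deduce from Rogawski's work that this character cannot be a congruence character. In §§4–5 we construct enough congruence characters to exhaust $H_1(X,\mathbb Z)$ for many planes. For the other planes, the descent lemmas of §2 move the curve to a commensurable plane where it is already excluded. We use the Cartwright–Steger classification, but no new computer calculation.

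## 2. Curves of self-intersection one

Let $\mathcal C=\{|z_1|^2+|z_2|^2<|z_3|^2\}\subset\mathbb C^3$, so that $\mathbb B=\mathcal C/\mathbb C^\times$. For a lattice $\Delta\subset PU(2,1)$, let $\tilde\Delta$ be its preimage in $SU(2,1)$. It contains the centre $\mu_3$.

A *form of weight $n$ and character $\varepsilon$* for $\Delta$ is a holomorphic function $f$ on $\mathcal C$, homogeneous of degree $-n$, with $f(\gamma z)=\varepsilon(\gamma)f(z)$ for $\gamma\in\tilde\Delta$. Setting $z_3=1$, we also view $f$ as a function on $\mathbb B$.

Let $X=\Pi\backslash\mathbb B$ be a fake projective plane. We identify torsion line bundles on $X$ with characters of $\Pi$. Sections of $K_X+\tau$ are then the forms of weight 3 and character $\tau$.

**Lemma 2.1.** *If $\tau\neq0$ is torsion, then $h^0(K_X+\tau)=1$ and $h^1(K_X+\tau)=h^2(K_X+\tau)=0$.*

*Proof.* We have $\chi(K_X+\tau)=1$ and $h^2(K_X+\tau)=0$. Serre duality and Hodge theory for unitary local systems give $h^1(K_X+\tau)=h^0(\Omega^1_X\otimes\tau)$.

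We finish with a classical argument. A nonzero $\omega\in H^0(\Omega_X^1\otimes\tau)$ gives a nonzero closed semipositive form $i\omega\wedge\bar\omega$ on $X$. Its cohomology class is nonzero and has square zero. This is impossible when $b_2=1$. ∎

For the rest of this section, suppose that $E\subset X$ is effective with $E^2=1$. Let $\tilde E$ be its preimage in $\mathbb B$. Since $3E\equiv K_X$ and $p_g=0$, Lemma 2.1 gives
$$h^0(2E)=h^0(3E)=1.\tag{1}$$

**Lemma 2.2.** *The divisor $\tilde E$ is smooth and connected. It is the divisor of a form $f$ of weight one, with a character $\varepsilon$ of $\tilde\Pi$ of finite order.*

*Proof.* The curve $E$ is smooth [CK, Lemma 2.5] and ample. By the Lefschetz theorem $\pi_1(E)\to\pi_1(X)$ is onto, so $\tilde E$ is connected.

The class $3E-K_X$ is torsion, so $3\tilde E$ is the divisor of a form of weight 3 with a character of finite order. As $\mathbb B$ is simply connected, this form has a holomorphic cube root $f$. ∎

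We keep the notation $f,\varepsilon$ throughout the paper. The following observation will be used repeatedly.

**Transfer.** Suppose $\tilde E$ is invariant under a second fake projective plane group $\Pi'$ commensurable with $\Pi$. Then $\Pi'\backslash\tilde E$ also has self-intersection one, because $(\Pi\cap\Pi')\backslash\mathbb B$ has the same degree over both planes.

**Lemma 2.3 (descent).** *Let $\Pi\subset\Delta$ have index 3. Suppose that, for $n=2$ or $n=3$, the character $\varepsilon^n$ extends to a character $\eta$ of $\tilde\Delta$. Then $\tilde E$ is $\Delta$-invariant.*

*Proof.* Let $\gamma_1=1,\gamma_2,\gamma_3$ represent $\tilde\Pi\backslash\tilde\Delta$, and put $f_i=f\circ\gamma_i$. The sum $\sum_i\eta(\gamma_i)^{-1}f_i^n$ is a form of weight $n$ and character $\eta$. By (1) it is a constant multiple of $f_1^n$. After rescaling $f_2$ and $f_3$, we obtain
$$f_2^n-f_3^n=cf_1^n,\qquad c\in\mathbb C.$$

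Suppose $\tilde E$ is not invariant. Then the divisors of $f_1,f_2,f_3$ are three distinct smooth connected curves, so no two of them share a germ. They define ample divisors on a common finite cover of $X$. Hence $f_2$ and $f_3$ have a common zero $x\in\mathbb B$.

In the factorial ring $\mathcal O_{\mathbb B,x}$, the germs $f_2,f_3$ are non-associate primes, so $c\ne0$. Therefore $f_1(x)=0$, and $f_1$ is prime as well. For each $\zeta\in\mu_n$, the non-unit $f_2-\zeta f_3$ divides $f_1^n$, so it is divisible by $f_1$. Taking two values of $\zeta$ gives $f_1\mid f_2$, a contradiction. ∎

**Lemma 2.4.** *Let $\Pi\subset\Delta$, where $\Delta$ contains a fake projective plane group $\Pi_0$ as a normal subgroup of odd index. Suppose $\varepsilon^3$ is the restriction of a character $\eta$ of $\Delta$ with $\eta^2=1$. Then $\tilde E$ is $\Delta$-invariant.*

*Proof.* We have $\eta\ne1$ because $p_g(X)=0$. Hence $\eta|_{\Pi_0}\neq1$.

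The group $\Delta/\Pi_0$ acts on $X_0=\Pi_0\backslash\mathbb B$ and on the flat line bundle $\eta$. Point stabilizers have odd order, so they act trivially on the fibres of $\eta$. By the holomorphic Lefschetz formula, $K_{X_0}+\eta$ and $K_{X_0}$ have the same equivariant Euler characteristic, namely the trivial representation.

By Lemma 2.1, $H^0(K_{X_0}+\eta)$ is therefore the trivial representation. So there is a nonzero form of weight 3 and character $\eta$ for $\Delta$. By (1) it is proportional to $f^3$. ∎

**Lemma 2.5.** *Suppose the torsion subgroup of $\operatorname{Pic}X$ is $A\times\mathbb Z/7$, with $A$ a 2-group. Suppose an automorphism $\sigma$ of order 3 acts trivially on $A$ and nontrivially on $\mathbb Z/7$. Then $\sigma E=E$.*

*Proof.* Replacing $\sigma$ by $\sigma^2$ if necessary, assume that it acts on $\mathbb Z/7$ as multiplication by 2. The class $\delta=\sigma E-E$ satisfies $\delta+\sigma\delta+\sigma^2\delta=0$, so $\delta\in\mathbb Z/7$. Then $\sigma^2E\sim E+3\delta$, and
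$$\sigma E+2\sigma^2E\sim3E+7\delta\sim3E.$$
By (1), $\sigma E+2\sigma^2E$ and $3E$ are the same divisor. ∎

## 3. Congruence forms of weight one vanish

Every fake projective plane group is commensurable with the arithmetic subgroups of a group of the following kind [PY, CS]. Let $k$ be a totally real field and $\ell/k$ a totally imaginary quadratic extension. Let $D$ be a central *division* algebra of degree 3 over $\ell$, with an involution of the second kind. Let $U$ and $G$ be its unitary and special unitary groups over $k$. At one real place $\infty$ we have $U(k_\infty)=U(2,1)$, and $U$ is compact at the other real places.

We use three published results.

**(R1)** Let $\pi$ be an infinite-dimensional irreducible summand of $L^2(U(k)\backslash U(\mathbb A_k))$. There is a unitary cuspidal representation of $GL_3(\mathbb A_\ell)$ whose component above $\infty$ is the local base change of $\pi_\infty$. See [Ro, §14.6, in particular Theorem 14.6.3, and Theorem 13.3.3]. Here it is essential that $D$ is a division algebra.

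**(R2)** Congruence subgroups of $G(k)$ have first Betti number zero [Ro, Theorem 15.3.1].

**(V)** A complex component of a unitary cuspidal representation of $GL_3$ is generic [Sh] and unitary. Hence its Langlands exponents, taken with respect to $|z|_{\mathbb C}=z\bar z$, have absolute value strictly less than $1/2$ [Vo].

The next theorem is modelled on Rogawski's proof of (R2), and may be known to specialists.

**Theorem 3.1.** *A form $f$ of weight one that is invariant under a congruence subgroup of $G(k)$ is zero.*

*Proof.* Suppose $f\ne0$. For a compact open subgroup $K_f\subset U(\mathbb A_{k,f})$, the reduced norms of elements of $\Delta=U(k)\cap K_f$ are roots of unity. So if $K_f$ is small enough, $\Delta$ lies in $G(k)$ and fixes $f$.

Put $e=(0,0,1)$. Define $\varphi(x)=f(x_\infty e)$ on the open and closed subset $\Delta\backslash U(k\otimes\mathbb R)$ of the compact space $U(k)\backslash U(\mathbb A_k)/K_f$, and extend it by zero. Let $\varphi_\pi\neq0$ be the orthogonal projection of $\varphi$ to some irreducible summand $\pi$.

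For $g\in U(2,1)$, acting by right translation,
$$\langle g\varphi_\pi,\varphi_\pi\rangle=\langle g\varphi,\varphi_\pi\rangle=\Phi(ge),\qquad \Phi(z)=\int_{\Delta\backslash U(k\otimes\mathbb R)}f(x_\infty z)\overline{\varphi_\pi(x)}\,dx.$$
The function $\Phi$ is holomorphic on $\mathcal C$ and homogeneous of degree $-1$. It is invariant under the stabilizer $U(2)$ of $e$, since $\varphi_\pi$ is. Hence $\Phi(z)=\|\varphi_\pi\|^2/z_3$.

Let $a_t$ be the standard split one-parameter subgroup, with eigenvalues $e^t,1,e^{-t}$. We obtain
$$\langle a_t\varphi_\pi,\varphi_\pi\rangle=\frac{\|\varphi_\pi\|^2}{\cosh t}.\tag{2}$$
In particular $\pi$ is infinite-dimensional.

The half-sum of the positive restricted roots takes the value $2t$ on $\log a_t$. So the $K$-finite matrix coefficients of a tempered representation are $O((1+t)e^{-2t})$ as $t\to+\infty$. By (2), $\pi_\infty$ is not tempered.

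Thus $\pi_\infty$ is the Langlands quotient of a principal series. The latter is induced from a character $\chi_1(\alpha)\chi_2(\beta)$ of the torus $\{\operatorname{diag}(\alpha,\beta,\bar\alpha^{-1}):|\beta|=1\}$, where $|\chi_1(e^t)|=e^{\nu t}$ with $\nu>0$. Its $K$-finite coefficients are $O((1+t)e^{(\nu-2)t})$; see [Kn, Chapters VII–VIII] for both estimates. By (2), $\nu\ge1$.

The base change of $\pi_\infty$ has Langlands parameter
$$\chi_1(z)\oplus\chi_2(z/\bar z)\oplus\chi_1(\bar z)^{-1}.$$
Its exponents are $\nu/2,\,0,\,-\nu/2$. This contradicts (R1) and (V). ∎

## 4. The lattices and their congruence characters

### 4.1. The classification

We recall the facts we need from [PY, CS]. The algebra $D$ ramifies exactly at the two places $\mathfrak p,\bar{\mathfrak p}$ above one place $v_0$ of $k$. Write $q_v$ for the order of the residue field of $k_v$, and put $q=q_{v_0}$.

Each fake projective plane group has finite index $N$ in the normalizer $\Gamma\subset PU(2,1)$ of a group
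$$\Lambda=G(k)\cap\prod_vP_v.$$
The $P_v$ are maximal parahoric subgroups, specified by a finite set $T$ of nonsplit places.

- $P_{v_0}=SL_1(D_{\mathfrak p})$. At the other split places, $P_v\cong SL_3(\mathcal O_v)$.
- At a nonsplit place, $P_v=SU(L)$ for a hermitian lattice $(L,h)$ of rank 3. If $v\notin T$, then $L$ is self-dual. If $v\in T$, then $L=\mathcal Oe\perp M$, with $h(e,e)$ a unit and $M^\vee=\varpi^{-1}M$. Here $\mathcal O$ and $\varpi$ are the integers and a uniformizer of $\ell_v$.

Let $\ell^1$ be the group of elements of norm one in $\ell$, and $\bar\Lambda$ the image of $\Lambda$ in $\Gamma$. We have $\Gamma=\Gamma_U/\ell^1$, where $\Gamma_U$ consists of the elements of $U(k)$ that normalize every $P_v$. The reduced norm embeds $\Gamma/\bar\Lambda$ in $\ell^1/(\ell^1)^3$. The group $\Gamma/\bar\Lambda$ has order 9 if $\zeta_3\in\ell$, and order 3 otherwise.

The label $a$ means $(k,\ell)=(\mathbb Q,\mathbb Q(\sqrt{-a}))$. The other pairs of fields are
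$$\mathcal C_2=(\mathbb Q(\sqrt5),k(\zeta_3)),\qquad \mathcal C_{10}=\Big(\mathbb Q(\sqrt2),k\big(\sqrt{-7+4\sqrt2}\,\big)\Big),$$
$$\mathcal C_{18}=(\mathbb Q(\sqrt6),k(\zeta_3)),\qquad\mathcal C_{20}=(\mathbb Q(\sqrt7),k(i)).$$
For these four pairs, the only ramified finite places of $\ell/k$ are $3$ for $\mathcal C_2$ and $17-$ for $\mathcal C_{10}$. The inert places occurring in any $T$ have prime residue fields.

The table lists $H_1(X,\mathbb Z)$ for all the fake projective plane groups in each $\Gamma$. We write $[m,n,\dots]$ for $\mathbb Z/m\times\mathbb Z/n\times\cdots$. The data are from [CS]; see also [GKMS, LY1, LY2, St].

| Fields | $q$ | $T$ | $N$ | $H_1(X,\mathbb Z)$ |
|---|---|---|---|---|
| $a=1$ | 5 | ∅ | 3 | [2,4,31], [2,3,4,4]† |
| | | {2} | 3 | [4,31] |
| $a=2$ | 3 | ∅ | 3 | [2,2,13], [2,2,2,2,3]† |
| | | {2} | 3 | [2,2,13] |
| $a=7$ | 2 | ∅ | 21 | [2,2,2,2], [2,7], [2,2,3,7] |
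| | | {7} | 21 | [2,2,2], [2,7], [2,2,7], [2,2,2,3] |
| | | {3} | 3 | [2,4,7], [2,2,3,4] |
| | | {3,7} | 3 | [4,7], [2,3,4] |
| | | {5} | 1 | [2,2,9] |
| | | {5,7} | 1 | [2,9] |
| $a=15$ | 2 | ∅ | 3 | [2,2,7], [2,2,2,9] |
| | | {5} | 3 | [2,7], [2,2,9] |
| | | {3} | 3 | [2,3,7], [2,2,2,3], [2,3] |
| | | {3,5} | 3 | [3,7], [2,2,3], [3] |
| $a=23$ | 2 | ∅ | 1 | [2,3,7] |
| | | {23} | 1 | [3,7] |
| $\mathcal C_2$ | 4 | ∅ | 9 | [2,7], [2,7,9], [2,9], [2,9], [2,3,3], [2,3,3] |
| | | {3} | 9 | [7] |
| $\mathcal C_{10}$ | 2 | ∅ | 3 | [2,7] |
| | | {17−} | 3 | [7] |
| $\mathcal C_{18}$ | 3 | ∅ | 9 | [2,2,13] |
| | | {2} | 3 | [2,3,13], [2,3], [2,3], [2,3,3]† |
| $\mathcal C_{20}$ | 2 | ∅ | 21 | [2,2,2,2,2,2] |
| | | {3+} | 3 | [4,7], [2,3,4] |
| | | {3−} | 3 | [4,7], [2,3,4] |

The three groups marked † are labelled $\{2I\}$ in [CS]. Each is the normalizer obtained by taking $P_2$ to be an Iwahori subgroup. It lies in both groups $\Gamma$ for its pair of fields, but is listed only once.

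We also use the following data from the classification.

- **(D1)** In each row with $N=9$ or $21$, the first plane is the only one whose group is normal in $\Gamma$. It has $N$ automorphisms.
- **(D2)** The plane $[2,7]$ in row $(a=7,\emptyset)$ has an automorphism of order 3, induced by an element of $\Gamma$.
- **(D3)** In row $(\mathcal C_2,\emptyset)$, $K_X$ is always divisible by 3 in $\operatorname{Pic}X$. The plane $[2,7,9]$ has $\operatorname{Aut}X=\mathbb Z/3$ and $H_1(X/\operatorname{Aut}X,\mathbb Z)=\mathbb Z/6$. See [LY1, Lemma 1 and Table 1].

### 4.2. Local characters

For $x\in\Gamma_U$, the ideal $(\operatorname{Nrd}x)$ has the form $(\mathfrak p/\bar{\mathfrak p})^m\mathfrak a^3$. This defines a homomorphism
$$\operatorname{val}:\Gamma\to\mathbb Z/3,\qquad x\mapsto m.$$

Reduction modulo $v$ gives the following standard quotients [Ti].

**(a)** $P_{v_0}$ surjects onto the norm-one subgroup of $\mathbb F_{q^3}^\times$, which is cyclic of order $q^2+q+1$. An element $x\in\Gamma$ acts on this quotient through $\operatorname{Gal}(\mathbb F_{q^3}/\mathbb F_q)$, and acts trivially exactly when $\operatorname{val}x=0$.

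**(b)** Let $v\notin T$ be ramified and odd. The action on $L/\varpi L$ gives $\rho_v:\Gamma\to SO_3(\mathbb F_{q_v})\cong PGL_2(\mathbb F_{q_v})$. In particular it gives a character of order 2.

**(c)** Let $v\in T$ be ramified and odd. The action on $L^\vee/L$ gives $\rho_v:\Gamma\to PSL_2(\mathbb F_{q_v})$. For $q_v=3$ it gives a character of order 3.

**(d)** Let $v\in T$ be inert. The action on the line $L/\varpi L^\vee$ gives $\psi_v:\Gamma_U\to\mu_{q_v+1}$. The action on $L^\vee/L$ gives $\Gamma\to PU_2(\mathbb F_{q_v})$, and this group is $S_3$ when $q_v=2$.

By strong approximation, $\Lambda$ is dense in $\prod P_v$. So these maps are surjective on $\Lambda$, and the maps at different places are independent.

The wildly ramified places need a direct calculation.

**Lemma 4.1.** *For $a=1$, the group $P_2$ has a continuous abelian quotient of order 8 if $2\notin T$, and of order 4 if $2\in T$. For $a=2$, it has one of order 4 in both cases.*

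*Proof.* Take $\varpi=1+i$ for $a=1$, and $\varpi=\sqrt{-2}$ for $a=2$.

*Case $2\notin T$.* After scaling $h$, the lattice $L$ has an orthonormal basis [J]. The isometries of $L/\varpi L$ are the permutation matrices. Hence $P_2=P'\rtimes S_3$, where $P'$ is the kernel of reduction and $s\in S_3$ is embedded as $\operatorname{sgn}(s)s$.

For $g\in P'$ write $g_{ij}=\delta_{ij}+\varpi b_{ij}$. Unitarity and $\det g=1$ give $b_{ij}\equiv b_{ji}$ and $\sum b_{ii}\equiv0\pmod\varpi$. Put
$$\chi(g)=1+g_{12}+g_{23}+g_{31}.$$

Let $a=2$. Then $\chi$ is an $S_3$-invariant homomorphism $P'\to(\mathcal O/\varpi^2)^\times\cong\mathbb Z/2$. It is nontrivial on $\left(\begin{smallmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{smallmatrix}\right)\oplus1$, where $\beta=\varpi(1+\varpi)$ and $\alpha\bar\alpha=-5$. Such an $\alpha$ exists because $-5\equiv3\pmod8$.

Let $a=1$. Norms of units are $1$ modulo 4, and the columns of $g$ have norm one. This forces all six off-diagonal $b_{ij}$ to have the same residue $b$ modulo $\varpi$. Modulo $\varpi^3$ we then have
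$$(gg')_{12}\equiv g_{12}+g'_{12}+\varpi^2(b_{11}b'+bb'_{22}+bb'),$$
$$g_{21}\equiv g_{12}+\varpi^2b(b_{11}+b_{22}).$$
The second congruence follows from the orthogonality of the first two columns, using $\overline{\varpi y}\equiv\varpi y+\varpi^2y\pmod{\varpi^3}$.

Sum each congruence over the cyclic permutations of the indices. The first shows that $\chi:P'\to(\mathcal O/\varpi^3)^\times\cong\mathbb Z/4$ is a homomorphism. The second shows that it is $S_3$-invariant. It is onto: if $J$ is the all-ones matrix, then $i\big(1+(i-1)J/3\big)$ lies in $P'$ and has $b=1$.

For both values of $a$, the invariant character $\chi$ extends to $P'\rtimes S_3$. Together with the sign character it gives the required quotient.

*Case $2\in T$.* On $M/\varpi M=\varpi L^\vee/\varpi L\cong\mathbb F_2^2$ consider the symplectic form $\langle m,m'\rangle=h(m,m')/\varpi$ and the function $Q(m)=h(m,m)/2\bmod2$. For $a=1$, $Q$ is a quadratic form with polar form $\langle\,,\rangle$. For $a=2$, $Q$ is linear.

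Replacing $e$ by $e+m_0$, with $m_0\in M$, changes the complement $M$ and replaces $Q$ by $Q+\langle\cdot,m_0\rangle$. So there is a unique class of $e$ modulo $\varpi L$ for which $Q$ is anisotropic (if $a=1$) or zero (if $a=2$). Choose $e$ in this class.

Every $g\in P_2$ fixes $e$ modulo $\varpi L$. Therefore $h(gM,e)=h(M,g^{-1}e)\subset\varpi^2\mathcal O$. The two off-diagonal blocks of $g$ are thus divisible by $\varpi$ and $\varpi^2$ respectively. It follows that the diagonal blocks $d(g)\in\mathcal O^\times$ and $A(g)\in GL(M)$ are multiplicative modulo $\varpi^3$.

Let $a=1$. Choose $m\in M$ with $Q(m)=1$. The reflection $r(x)=x+(i-1)h(x,m)m/h(m,m)$ preserves $L$. Then $ir\in P_2$, and $d(ir)=i$ has order 4 modulo $\varpi^3$.

Let $a=2$. From $h(ge,ge)=h(e,e)$ we get $d\bar d\equiv1\pmod4$, so $d\equiv1\pmod{\varpi^2}$. Hence $A$ defines a homomorphism to
$$SL_2(\mathcal O/\varpi^2)=\mathfrak{sl}_2(\mathbb F_2)\rtimes S_3\cong\langle1+\varpi\rangle\times S_4.$$
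Since $Q=0$, Hensel's lemma gives $M$ a basis of isotropic vectors with $h(m_1,m_2)=\varpi$. In the basis $m_1,m_2,e$, the group $P_2$ contains $SL_2(\mathbb Z_2)$ and $\operatorname{diag}(t,\bar t^{-1},\bar t/t)$ with $t=1+\varpi$. These elements generate the abelianization $(\mathbb Z/2)^2$ of the target. ∎

### 4.3. A criterion

Call a character of a finite-index subgroup of $\Gamma$ or $\tilde\Gamma$ *congruence* if it is defined and trivial on some congruence subgroup of $G(k)$.

**Lemma 4.2.** *Suppose that $\zeta_3\notin\ell$, or that the row is $(\mathcal C_{18},\{2\})$.*

1. *$\tilde\Gamma$ has a congruence character $\varepsilon_0$ with $\varepsilon_0(\zeta)=\zeta^{-1}$ for $\zeta\in\mu_3$.*
2. *If a fake projective plane group $\Pi\subset\Gamma$ has $|H_1(X,\mathbb Z)|$ congruence characters, then Theorem A holds for $X$.*

*Proof.* Put $\Lambda'=\Lambda$ in the first case, and $\Lambda'=\Lambda\cap\ker\psi_2$ in the second. Then $\Lambda'$ contains $[\Gamma_U,\Gamma_U]=[\tilde\Gamma,\tilde\Gamma]$, and $\Lambda'\cap\mu_3=1$. So $\mu_3$ embeds in the finite abelian group $\tilde\Gamma/\Lambda'$. This proves part 1.

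In part 2, suppose $E$ exists. Then $\varepsilon/\varepsilon_0$ is a character of $\Pi$, hence congruence. So $\varepsilon$ is congruence, contradicting Theorem 3.1. ∎

To count characters we use the following elementary fact.

**(C)** If $\Pi/(\Pi\cap\bar\Lambda)$ has order 3, then every $\Pi$-invariant character of $\Pi\cap\bar\Lambda$ has three extensions to $\Pi$.

### 4.4. Torsion

The order of a finite subgroup of $\Gamma$ divides $N$, because $\Gamma$ has a torsion-free subgroup of index $N$.

An element of order 3 lifts to a nonscalar $x\in\Gamma_U$ with $x^3=c\in\ell^1$. Since $\ell(x)$ is a cubic field, $\operatorname{Nrd}x=c$ is not a cube. So $\bar\Lambda$ has no element of order 3.

A torsion-free subgroup of index $N$ that contains the image of a congruence subgroup has Euler characteristic 3, and has $b_1=0$ by (R2). It is therefore one of the fake projective plane groups listed for $\Gamma$.

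**Lemma 4.3.** *The kernel of $\rho_v$ is torsion-free in the following cases: $a=7$, $v=7$, $T\subset\{7\}$; and $a=15$, $v=3$, $T\subset\{5\}$.*

*Proof.* Let $a=7$. The kernel embeds in an extension of a 2-group by a pro-7 group, so we need only exclude elements of order 7. Such an element lifts to $x$ with $x^7=c\in\ell^1$. Since $c^3=(\operatorname{Nrd}x)^7$, we may rescale so that $x^7=1$. Then $x$ acts trivially on $L^\vee/L$ and on $L/\varpi L^\vee$. So $(x-1)^2/\sqrt{-7}$ is integral at 7. This is false for a primitive seventh root of unity.

Let $a=15$. An element of order 3 in the kernel lifts to $x\equiv1\pmod\varpi$. Then $c=x^3$ is a non-cube in $\ell^1$, and $c\equiv1\pmod{\varpi^2}$. The field $\ell$ has class number 2 and units $\pm1$, and $c_0=(1+\sqrt{-15})/4$ generates $(\mathfrak p/\bar{\mathfrak p})^{\pm1}$. Hence $c\in c_0^{\pm1}(\ell^1)^3$. But cubes in $\ell^1$ are congruent to $\pm1$ modulo $\varpi^2$, and $c_0$ is not. ∎

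## 5. Proof of Theorem A

A fake projective plane is determined by its group up to complex conjugation, and Theorem A is invariant under conjugation. So it suffices to treat the 50 groups in the table. Steps 1–7 treat $21,12,5,3,1,3,5$ groups respectively.

### Step 1. The first plane in each row with $N>1$

For $N=21$, Theorem A is known by [Ke, GKMS]; see [CK, §1]. For $(\mathcal C_{18},\emptyset)$ it is a case of [CK, Theorem 1.3].

In every other such row except $(\mathcal C_{18},\{2\})$, the group $\bar\Lambda$ is torsion-free of index $N$, by §4.4. So it is a fake projective plane group. By (a)–(d) and Lemma 4.1, $\Lambda$ has an abelian congruence quotient of the following order.

| Fields | Sets $T$ | Orders |
|---|---|---|
| $a=1$ | ∅; {2} | 31·8; 31·4 |
| $a=2$ | ∅; {2} | 13·4; 13·4 |
| $a=7$ | {3}; {3,7} | 7·4·2; 7·4 |
| $a=15$ | ∅; {5}; {3}; {3,5} | 7·2·2; 7·2; 7·3·2; 7·3 |
| $\mathcal C_{10}$ | ∅; {17−} | 7·2; 7 |
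| $\mathcal C_{20}$ | {3+}; {3−} | 7·4; 7·4 |
| $\mathcal C_2$ | ∅; {3} | 21·2; 21 |

Outside $\mathcal C_2$, the factor $7$, $13$ or $31$ identifies $\bar\Lambda$ with the first entry of its row. The displayed order equals $|H_1|$, so Lemma 4.2 applies.

For $\mathcal C_2$, the group $\Pi=\bar\Lambda$ is the first entry by (D1). Here $\tilde\Pi=\Lambda$ has at most $3|H_1|$ characters, which is the displayed number. So all its characters are congruence, and Theorem 3.1 applies.

Finally consider $(\mathcal C_{18},\{2\})$, and put $\Pi=\ker(\operatorname{val})$. The field $\ell=\mathbb Q(\sqrt{-2},\sqrt{-3})$ has class number one. So if $x\in\Gamma_U$ lifts an element of $\Pi$, then $c=\operatorname{Nrd}x$ is a unit times a cube. Thus $c^2=c/\bar c$ is a root of unity times a cube, and $c\in\langle\zeta_3\rangle(\ell^1)^3$. It follows that $[\Pi:\bar\Lambda]=[\Gamma:\Pi]=3$.

An element of order 3 in $\Pi$ would lift to $x$ with $x^3=\zeta_3^{\pm1}$. This is impossible, because $\psi_2(x^3)=1$ while $\psi_2(\zeta_3)\ne1$. So $\Pi$ is a fake projective plane group. By (a), the sign character in (d), and (C), it has $13\cdot2\cdot3$ congruence characters. It is therefore the entry $[2,3,13]$, and Lemma 4.2 applies.

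**Consequence.** In any row with $N>1$, transfer now gives a contradiction as soon as $\tilde E$ is $\Gamma$-invariant.

### Step 2. The other planes with $N=3$, except $[2,3,4,4]$, $[2,2,2,9]$ and $[2,2,9]$

We claim that the square of every character of $\Pi$ extends to $\Gamma$.

In all cases but one, the odd part of $H_1$ is $\mathbb Z/3$. Its characters come from $\Gamma/\bar\Lambda$, because $\Pi\not\subset\bar\Lambda$. The exception is $[2,3,3]$†. That group has index 3 and does not contain $\bar\Lambda$, so it surjects onto $\Gamma/\bar\Lambda=(\mathbb Z/3)^2$. Thus in every case all characters of odd order extend.

The 2-part of $H_1$ has exponent at most 2, except for $[2,2,3,4]$ and $[2,3,4]$. In those rows, (d) with $q_v=3$ and (C) give a character of $\Gamma$ of order 4. It still has order 4 on $\Pi$, since the index is odd. Its square generates the group of squares of characters of 2-power order. This proves the claim.

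Hence $\varepsilon^2=\varepsilon_0^2(\varepsilon/\varepsilon_0)^2$ extends to $\tilde\Gamma$. By Lemma 2.3, $\tilde E$ is $\Gamma$-invariant, a contradiction.

### Step 3. The four planes with $N=1$, and $[2,3,4,4]$†

For $a=7$ and $T=\{5\},\{5,7\}$, statements (b), (d) and (C) give $2\cdot6\cdot3$ and $6\cdot3$ congruence characters respectively.

For $a=23$, the class group of $\ell$ has order 3 and is generated by $\mathfrak p$. This forces $\operatorname{val}=0$ on $\Gamma$. So (a), (b) and (C) give $7\cdot2\cdot3$ congruence characters for $T=\emptyset$, and $7\cdot3$ for $T=\{23\}$.

For $[2,3,4,4]$†, let $I=P\cap P^*$ be the Iwahori subgroup at 2. It has index 3 in each of the two maximal parahorics $P,P^*$. By Lemma 4.1, their characters restrict to groups of characters of $I$ of orders 8 and 4. These two groups intersect trivially, because the amalgam $P*_IP^*=G(\mathbb Q_2)$ is perfect. So $I$ has a group of 32 continuous characters.

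The norm-one group of $\mathbb Q_2(i)$ is pro-2, so $U(\mathbb Q_2)$ is the direct product of its centre and $G(\mathbb Q_2)$. Hence $\Pi$ maps to $I$, with dense image. Together with $\Gamma/\bar\Lambda$ this gives $32\cdot3$ congruence characters of $\Pi$.

In all five cases the count equals $|H_1|$, and Lemma 4.2 applies.

### Step 4. The plane $[2,2,3,7]$ for $a=7$, and the planes $[2,2,2,9]$, $[2,2,9]$ for $a=15$

Put $r=7$ if $a=7$, and $r=3$ if $a=15$. A Sylow 2-subgroup $S$ of $SO_3(\mathbb F_r)$ is dihedral of order $2(r+1)$ and has index $N$. It stabilizes a non-isotropic line, spanned by the reduction of some $e\in L$. By Lemma 4.3, $\Pi=\rho_r^{-1}(S)$ is torsion-free. So it is a fake projective plane group.

The abelianization of $S$ gives four characters of $\Pi$. Moreover,
$$x\longmapsto h(xe,e)/h(e,e)\bmod\varpi^2$$
is a homomorphism on the preimage of $\Pi$ in $\Gamma_U$. Indeed, the off-diagonal blocks of $x$ with respect to $\mathcal Oe\perp e^\perp$ are divisible by $\varpi$.

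The $r$-primary part of this homomorphism has order $r$ on $\Pi\cap\bar\Lambda$. To see this, use strong approximation and the element $\operatorname{diag}(t,t^{-1},1)$, in an orthogonal basis starting with $e$, where $t=(1+\sqrt{-a})/(1-\sqrt{-a})$.

For $(a=15,\emptyset)$, (b) gives one more quadratic character, at the place 5. By (C), $\Pi$ has $84$, $72$ and $36$ congruence characters in the rows $(a=7,\emptyset)$, $(a=15,\emptyset)$ and $(a=15,\{5\})$ respectively. This identifies $\Pi$ with the stated entry, and Lemma 4.2 applies.

### Step 5. The plane $[2,7]$ in row $(a=7,\emptyset)$

The field $\mathbb Q(\sqrt{-7})$ has class number one and units $\pm1$. So $\ker(\operatorname{val})=\bar\Lambda$ whenever $a=7$.

Since $H_1$ has no 3-torsion, $\Pi\subset\bar\Lambda$, with index 7. The characters of order 7 in (a) are nontrivial on $\Pi$. Otherwise $\Pi$ would be their kernel, and hence normal in $\Gamma$, contrary to (D1).

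The automorphism $\sigma$ in (D2) is induced by an element outside $\bar\Lambda$, because $3\nmid[\bar\Lambda:\Pi]$. By (a) it acts nontrivially on $\mathbb Z/7$. Lemma 2.5 gives $\sigma E=E$.

So the torsion class $3E-K_X$ is $\sigma$-invariant, and has order at most 2. The unique character of $\Pi$ of order 2 is the restriction of the character in (b). By Lemma 2.4, $\tilde E$ is $\Gamma$-invariant, a contradiction.

### Step 6. The three remaining planes in row $(a=7,\{7\})$

A Sylow 2-subgroup $S$ of $PSL_2(\mathbb F_7)$ lies in two non-conjugate subgroups $A_1,A_2\cong S_4$, which together generate $PSL_2(\mathbb F_7)$. Put
$$\Gamma_i=\rho_7^{-1}(A_i),\qquad\Pi_i=\Gamma_i\cap\bar\Lambda,\qquad\Pi_M=\rho_7^{-1}(S).$$
By §4.4, the groups $\Pi_1,\Pi_2,\Pi_M$ are torsion-free of index 21, and are fake projective plane groups.

The group $\Pi_M$ surjects onto $\Gamma/\bar\Lambda$, so it is the entry $[2,2,2,3]$. This is Mumford's plane. By (a), each $\Pi_i$ has a character of order 7.

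The groups $\Pi_1$ and $\Pi_2$ are not isomorphic. By Mostow rigidity an isomorphism would come from a $\mathbb Q$-automorphism of $G$, and this is conjugation by an element of $U(\mathbb Q)$ because $D\not\cong D^{\mathrm{op}}$. Each $\Pi_i$ fixes only one vertex of the Bruhat–Tits tree at 7, since $A_i$ has no fixed point on $\mathbb P^1(\mathbb F_7)$. The conjugating element would fix this vertex, and so would conjugate $A_1$ to $A_2$ in $PSL_2(\mathbb F_7)$. Thus $\Pi_1,\Pi_2$ are the entries $[2,7]$ and $[2,2,7]$, in some order.

Suppose $E$ lies on $\Pi_M\backslash\mathbb B$. As in Step 2, $\varepsilon^2$ extends to $\tilde\Gamma$. Apply Lemma 2.3 to both inclusions $\Pi_M\subset\Gamma_i$. Then $\tilde E$ is invariant under $\langle\Gamma_1,\Gamma_2\rangle=\Gamma$, a contradiction.

Suppose $E$ lies on $\Pi_i\backslash\mathbb B$. A generator $\sigma$ of $\Gamma_i/\Pi_i\cong\mathbb Z/3$ acts nontrivially on $\mathbb Z/7$, by (a). It fixes the sign character of $A_i$, so it acts trivially on the 2-torsion, which has order at most 4. By Lemma 2.5, $\tilde E$ is invariant under $\Gamma_i\supset\Pi_M$. Transfer gives a curve of self-intersection one on Mumford's plane, which we have just excluded.

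### Step 7. The five remaining planes in row $(\mathcal C_2,\emptyset)$

Put $X_0=\bar\Lambda\backslash\mathbb B$. By Step 1, $\tilde E$ is not $\bar\Lambda$-invariant. Let $\eta$ be the quadratic character of $\Gamma$ from (b). It restricts to the unique character of $\Pi$ of order 2. By (D3), the character $\tau=\varepsilon^3$, which corresponds to $3E-K_X$, is the cube of a character of $\Pi$.

If $H_1=[2,3,3]$, then $\tau^2=1$, and Lemma 2.4 gives a contradiction.

Otherwise $H_1$ is $[2,9]$ or $[2,7,9]$. Put $\Delta=\Pi\bar\Lambda$, a normal subgroup of $\Gamma$. The group $\Delta/\bar\Lambda$ is a nontrivial quotient of $H_1$ of exponent 3, so it has order 3. Hence $[\Delta:\Pi]=3$, and every character of $\Pi$ of order dividing 6 extends to $\Delta$. By Lemma 2.3, it suffices to show that $\tau$ extends to $\Delta$.

For $[2,9]$ this is clear, since $\tau^6=1$.

For $[2,7,9]$ we have $\tau^{42}=1$. If $\Delta$ acts trivially on the subgroup $\mathbb Z/7$ of $H_1(X_0,\mathbb Z)$, then $\Delta$ has a character of order 7. This character is nontrivial on $\Pi$, so $\tau$ extends.

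Suppose instead that $\Delta$ acts nontrivially on $\mathbb Z/7$. With $f_i$ as in Lemma 2.3, the product $f_1f_2f_3$ is a form of weight 3 for $\Delta$ with some character. The restriction of that character to $\bar\Lambda$ is $\Delta$-invariant, and it is nontrivial because $p_g(X_0)=0$. So it equals $\eta$. By Lemma 2.1 applied to $X_0$, the divisor of $f_1f_2f_3$ is $\Gamma$-invariant.

Thus the $\Gamma$-orbit of $\tilde E$ consists of exactly three curves. Its stabilizer $\Sigma$ has index 3 in $\Gamma$, and $\Sigma\cap\Delta=\Pi$. So $\Pi$ is normal of index 3 in $\Sigma$, and both $E$ and $\tau$ are invariant under $\Sigma/\Pi=\operatorname{Aut}X$.

An invariant character of $\Pi$ of order 7 would extend to a character of $\Sigma$ of order 7. That character would be trivial on all point stabilizers, and so would descend to $X/\operatorname{Aut}X$, contrary to (D3). Therefore $\tau^6=1$, and $\tau$ extends to $\Delta$.

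This completes the proof of Theorem A, and hence of Theorem B. ∎

## 6. A corollary and a remaining question

**Corollary C.** *Every irreducible curve on a fake projective plane has geometric genus at least 4.*

*Proof.* For a curve $C$ of geometric genus $g$, the Schwarz lemma gives $K_X\cdot C\le3(g-1)$. The inequality is strict because $X$ contains no totally geodesic curve; see [CK, Lemma 2.4 and the proof of Lemma 2.5]. Theorem A gives $K_X\cdot C\ge6$, so $g>3$. ∎

Theorem B extends the bicanonical embedding of [BK] from one pair to all fifty. We have not proved that the ideal of the image is always generated by 84 cubics, as it is for the pair in [BK].
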